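\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\e}{\mathrm{e}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\1}{\mathbf{1}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtheorem{stat}{Statement}[section]
\newtheorem{proposition}[stat]{Proposition}
\newtheorem{corollary}[stat]{Corollary}
\newtheorem{theorem}[stat]{Theorem}
\newtheorem{lemma}[stat]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Logarithmic fluctuations and freezing for the\\
fractional stochastic heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u$ solve $\partial_tu=-(-\Delta)^{\alpha/2}u+u\xi$ on the line, where $\xi$ is space-time white noise, and let $h=\log u$. For $\alpha=2$, $h$ solves the KPZ equation and fluctuates on the scale $t^{1/3}$. We prove that for every $\alpha\in(1,2)$ the fluctuations are at most logarithmic. For flat data, $h_t(x)=\lambda t+O(\log t)$. The moment Lyapunov exponents freeze exactly at the order $1/(1+\alpha)$, and the associated polymer wanders farther than every power of $t$. As $\alpha\uparrow2$, the speed $\lambda$ tends to $-1/54$, and not to the KPZ value $-1/48$. The logarithmic bound holds also for lattice polymers with power-law steps, in every dimension and at every positive temperature.
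\end{abstract}

\section{Introduction and main results}

The subject of this paper is the equation
\begin{equation}\label{SHE}
\frac{\partial}{\partial t}u_t(x)=-(-\Delta)^{\alpha/2}u_t(x)+u_t(x)\,\xi
\qquad(t>0,\ x\in\R),\tag{SHE}
\end{equation}
in which $\alpha\in(1,2]$ and $\xi$ is space-time white noise. The initial data are either \emph{flat}, $u_0\equiv1$, or the \emph{narrow wedge}, $u_0=\delta_0$. In both cases there is a unique mild solution, and it is strictly positive \cite{CD,CK}. We set
\[
h_t(x):=\log u_t(x).
\]

Foondun, Khoshnevisan and Mahboubi \cite{FKM} studied \eqref{SHE} with a general Lipschitz coefficient. Their Section 10 shows that, at a fixed time, the small spatial increments of $h_t$ are those of a multiple of fractional Brownian motion of index $(\alpha-1)/2$. This local theory has since been extended to other noises; see, for instance, \cite{Wang,QTWX}.

When $\alpha=2$, $h$ is the Hopf--Cole solution of the KPZ equation, and the local picture persists at large scales. Brownian motion is invariant up to height shifts \cite{BG}, the height fluctuates on the scale $t^{1/3}$, and the transversal scale is $t^{2/3}$ \cite{ACQ,BQS}. Our aim is to find out what replaces this when $\alpha<2$. With additive noise the fluctuations have order $t^{(\alpha-1)/(2\alpha)}$, and one might expect the multiplicative noise to raise this exponent, as it does for $\alpha=2$. The opposite happens.

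\begin{theorem}\label{th:main}
Let $1<\alpha<2$ and $r\ge1$.
\begin{enumerate}
\item[(i)] For flat data there is a number $\lambda=\lambda(\alpha)\in(-\infty,0)$ such that, for all $t\ge3$, $x\in\R$ and $a\ge0$,
\begin{align*}
\P\{h_t(x)>\lambda t+a\}&\le\e^{-a/(1+\alpha)},\\
\P\{h_t(x)<\lambda t-8(1+\alpha)\log t-a\}&\le C_r\,\e^{-ra}.
\end{align*}
\item[(ii)] For flat data and for the narrow wedge,
\[
\E\,|h_t(0)-\E h_t(0)|^r\le C_r(\log t)^r\qquad(t\ge3).
\]
\end{enumerate}
The constants $C_r$ depend only on $r$ and $\alpha$.
\end{theorem}

Thus the growth exponent is $0$ for every $\alpha<2$. The quantity $u_t(0)$ is the partition function of a directed polymer whose reference process is the symmetric $\alpha$-stable process $X$ \cite{CSZ}. Earlier work on long-range polymers concerns mainly their phase diagram and localization \cite{Comets,Wei,Bates}. The only general upper bounds that we know for their fluctuations in strong disorder come from concentration of measure, and have order $t^{1/2}$; see \cite{AZ} for a logarithmic gain in the nearest-neighbor model. We know of no earlier determination of the growth exponent.

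Theorem \ref{th:main} recalls the behavior of polymers on trees \cite{DS}. Our second result carries the comparison further. It identifies the freezing point, shows that the wandering exponent is infinite, and shows that the logarithm in Theorem \ref{th:main}(i) cannot be removed. We write $\mathbf{Q}_t$ for the law of the polymer of length $t$ that starts at $0$ and has a free endpoint; see \eqref{eq:Q}.

\begin{theorem}\label{th:freeze}
Let $1<\alpha<2$, and consider flat data.
\begin{enumerate}
\item[(i)] The limit $\gamma(\theta):=\lim_{t\to\infty}t^{-1}\log\E[u_t(0)^\theta]$ exists for every $\theta\le1$, and
\[
\gamma(\theta)=\lambda\theta\quad\text{if }\theta\le\frac1{1+\alpha},
\qquad
\gamma(\theta)>\lambda\theta\quad\text{if }\frac1{1+\alpha}<\theta\le1.
\]
\item[(ii)] For all $A,\varepsilon>0$ and all large $t$,
\[
\E\,\mathbf{Q}_t\Big\{\sup_{s\le t}|X_s|\le t^A\Big\}\le\exp(-t^{1-\varepsilon}).
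\]
\item[(iii)] For every $b<1+\alpha$, the integers $n$ such that $\E h_n(0)\le\lambda n-b\log n$ have density one.
\end{enumerate}
\end{theorem}

There is no freezing at positive orders when $\alpha=2$. In our normalization,
\begin{equation}\label{eq:GL}
\gamma(\theta)=\frac{\theta^3-\theta}{48}\qquad\text{for all $\theta>0$, when $\alpha=2$}.
\end{equation}
This is due to Das and Tsai \cite{DT} for the narrow wedge, and to Ghosal and Lin \cite{GL} for flat data. The speed of the KPZ equation is $-1/48$. A comparison with \eqref{eq:GL} shows that the speed jumps at $\alpha=2$, by an explicit amount.

\begin{corollary}\label{cor:jump}
For every $\theta\in(0,1]$,
\[
\lim_{\alpha\uparrow2}\frac{\gamma(\theta)}{\theta}=\frac{\max(\theta,1/3)^2-1}{48}.
\qquad\text{In particular,}\qquad
\lim_{\alpha\uparrow2}\lambda(\alpha)=-\frac1{54}.
\]
\end{corollary}

We also record a much simpler fact about the gradient. It shows that the fractional Brownian description of \cite{FKM} does not extend to large distances, however long one waits.

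\begin{proposition}\label{pr:gradient}
Let $1<\alpha<2$ and $r\ge1$. For both kinds of data, all $t\ge2$ and all $x,y\in\R$,
\[
\big\{\E\,|h_t(x)-h_t(y)|^r\big\}^{1/r}\le(1+\alpha)\log(1+|x-y|)+C_r.
\]
\end{proposition}

Theorems \ref{th:main} and \ref{th:freeze} use no exact solvability. Section \ref{sec:lattice} gives their counterparts for polymers on $\Z^d$ with steps of any power-law tail, including those of finite variance.

Let us describe the method. An event of probability $\pi$ that depends only on the nearby noise occurs somewhere within distance about $1/\pi$, and the polymer can jump there at the cost of a factor $\pi^{1+\alpha}$. This suggests that the typical size of $u_t$ is its $L^{1/(1+\alpha)}$ norm. The obstacle is that, by Theorem \ref{th:freeze}(ii), $u_t$ depends on the noise at superpolynomial distances. So even one independent attempt is expensive. However, a path has already paid for its longest jump. We cut the path at that jump and rearrange the pieces so that the jump comes first. Lengthening it by a factor $N$ then buys about $N/t$ independent attempts. For Theorem \ref{th:freeze} we play two estimates against each other: high peaks are rare, and yet every unit interval that carries some mass has a fair chance to produce one.

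Some of the ingredients have precedents. Independent attempts are used to control fluctuations on trees and tree-like graphs by Dekking and Host \cite{DH} and by Benjamini and Zeitouni \cite{BZ}. Inequality \eqref{eq:sub} is the fractional-moment bound of Comets and Vargas \cite{CV}. Restarting a polymer at its high peaks is a device of Junk \cite{Junk} and of Junk and Lacoin \cite{JL} in the study of weak disorder. The sensitivity of a front to a cutoff, which lies behind Proposition \ref{pr:cutoff}, was discovered by Brunet and Derrida \cite{BD}.

We write $\|Y\|_r:=\{\E|Y|^r\}^{1/r}$ for every $r>0$, and $\E Y^\theta$ means $\E[Y^\theta]$. The letters $c,C$ stand for positive constants that may change from line to line.

\section{Preliminaries}\label{sec:prelim}

Let $p_t$ be the density of $X_t$, so that $\hat p_t(\chi)=\e^{-t|\chi|^\alpha}$. Then
\begin{equation}\label{eq:p}
p_t(x)\le C\min\big(t^{-1/\alpha},\,t|x|^{-1-\alpha}\big).
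\end{equation}
Here $C$ does not depend on $\alpha\in(1,2]$, because $p_t$ is symmetric and unimodal, and the truncation inequality for characteristic functions bounds the probability of $\{|X_t|>a\}$ by $8ta^{-\alpha}$. When $\alpha<2$ the reverse of \eqref{eq:p} holds as well, with a constant that depends on $\alpha$ \cite{BlG}. It follows that $\min\{p_s(x),p_t(y)\}\le Cp_{s+t}(x+y)$, and hence
\begin{equation}\label{eq:bridge}
\frac{p_s(x)p_t(y)}{p_{s+t}(x+y)}\le C\big(s^{-1/\alpha}+t^{-1/\alpha}\big).
\end{equation}
A direct computation gives \eqref{eq:bridge} for $\alpha=2$ too.

Fix $s<t$, and let $\mathbf{P}_{x,y}$, with expectation $\mathbf{E}_{x,y}$, be the law of the bridge of $X$ from $(s,x)$ to $(t,y)$. Let $G$ be an event for the path. For $s<s_1<\dots<s_k<t$, let $g_k$ be the density of $\mathbf{P}_{x,y}\{G,\,X_{s_1}\in\d z_1,\dots,X_{s_k}\in\d z_k\}$. Define
\begin{equation}\label{eq:chaos}
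\cZ_{s,t}(x,y;G):=p_{t-s}(y-x)\Big[\mathbf{P}_{x,y}(G)+\sum_{k\ge1}\int g_k\,\xi(\d s_1\,\d z_1)\cdots\xi(\d s_k\,\d z_k)\Big].
\end{equation}
We omit $G$ when it is the whole path space, and we use versions that are jointly measurable in $(x,y)$.

\begin{lemma}\label{lem:Z}
Let $1<\alpha\le2$.
\begin{enumerate}
\item[(i)] The series \eqref{eq:chaos} converges in $L^2(\P)$. Its sum is nonnegative and additive in $G$. If $G_1$ and $G_2$ concern the path on $[s,v]$ and $[v,t]$ respectively, then
\[
\cZ_{s,t}(x,y;G_1\cap G_2)=\int\cZ_{s,v}(x,z;G_1)\,\cZ_{v,t}(z,y;G_2)\,\d z.
\]
\item[(ii)] The ratio $W:=\cZ_{s,t}(x,y)/p_{t-s}(y-x)$ has mean one. For every $r>0$ we have $\E W^{-r}\le C_r$, uniformly in $x,y$ and in $t-s\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $g_k$ is dominated by the joint density of the bridge. That density has integral one in $z_1,\dots,z_k$, and by \eqref{eq:bridge} it is at most
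\[
\prod_{i=1}^kC\big[(s_i-s_{i-1})^{-1/\alpha}+(t-s_i)^{-1/\alpha}\big]\qquad(s_0:=s).
\]
Fix $\beta\in(1,\alpha)$. The $L^\beta$ norm of this product over the time simplex is at most $C^k$. H\"older's inequality therefore gives $\int g_k^2\le C^k/(k!)^{1-1/\beta}$. So the series converges, and $\E W^2\le M$ for a constant $M$, uniformly as in (ii).

For bounded $f\in L^2(\R_+\times\R)$, termwise integration gives
\begin{equation}\label{eq:S}
\E\Big[\cZ_{s,t}(x,y;G)\,\e^{\xi(f)-\frac12\int f^2}\Big]
=p_{t-s}(y-x)\,\mathbf{E}_{x,y}\Big[\1_G\,\e^{\int_s^tf(v,X_v)\d v}\Big].
\end{equation}
These identities determine $\cZ_{s,t}(x,y;G)$. The composition rule in (i) thus follows from the Markov property of $X$.

Let $e_1,e_2,\dots$ be an orthonormal basis of $L^2(\R_+\times\R)$ that consists of bounded functions, and put $a_i:=\int_s^te_i(v,X_v)\,\d v$. By \eqref{eq:S}, and as in \cite{QRV},
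\[
\E\big[\cZ_{s,t}(x,y;G)\,\big|\,\xi(e_1),\dots,\xi(e_m)\big]
=p_{t-s}(y-x)\,\mathbf{E}_{x,y}\Big[\1_G\exp\sum_{i\le m}\big(a_i\xi(e_i)-\tfrac12a_i^2\big)\Big].
\]
This proves nonnegativity. Let $W_m$ be the corresponding conditional expectation of $W$. The same formula shows that $\log W_m$ is a convex function of a standard Gaussian vector.

By Ehrhard's inequality for convex sets \cite{Ehrhard}, the function $\phi(a):=\Phi^{-1}(\P\{\log W_m\le a\})$ is concave, where $\Phi$ is the normal distribution function. We use this as in \cite{PV}. The Paley--Zygmund and Markov inequalities give
\[
\phi(-\log2)\le\Phi^{-1}\Big(1-\frac1{4M}\Big)<\Phi^{-1}\Big(1-\frac1{8M}\Big)\le\phi(\log8M).
\]
By concavity, $\phi(-a)\le C-ca$ for $a\ge\log2$, with constants that depend only on $M$. Hence $\E W_m^{-r}\le C_r$, and Fatou's lemma proves (ii).
\end{proof}

When a set appears as an argument of a kernel, that variable is integrated over the set. The symbol $\star$ stands for the whole space. Picard iteration shows that $u_t(x)=\cZ_{0,t}(\star,x)$ for flat data, and $u_t(x)=\cZ_{0,t}(0,x)$ for the narrow wedge. By time reversal, $\cZ_{0,t}(\star,0)$ and $\cZ_{0,t}(0,\star)$ have the same law. The polymer measure is
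\begin{equation}\label{eq:Q}
\mathbf{Q}_t(G):=\cZ_{0,t}(0,\star;G)/\cZ_{0,t}(0,\star).
\end{equation}

We shall use Jensen's inequality repeatedly in the following form. Let $\varrho$ be a random finite measure of total mass $|\varrho|$, independent of a nonnegative random field $\Psi$. Then, for $\theta\in(0,1]$ and $r>0$,
\begin{gather}
|\varrho|^\theta\inf\E\Psi^\theta\le\E\Big[\Big(\int\Psi\,\d\varrho\Big)^\theta\,\Big|\,\varrho\Big]\le|\varrho|^\theta\sup(\E\Psi)^\theta,\label{eq:J}\\
\E\Big[\Big(\int\Psi\,\d\varrho\Big)^{-r}\,\Big|\,\varrho\Big]\le|\varrho|^{-r}\sup\E\Psi^{-r}.\label{eq:Jneg}
\end{gather}
The infimum and the suprema may be taken over any set that carries $\varrho$.

\begin{proof}[Proof of Proposition \ref{pr:gradient}]
Let $s>0$ and $1\le t-s\le2$. Since $u_t(x)=\int u_s(y)\cZ_{s,t}(y,x)\,\d y$, Lemma \ref{lem:Z} and \eqref{eq:Jneg} show that
\begin{equation}\label{eq:onestep}
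u_t(x)=(p_{t-s}*u_s)(x)\,W_x,\qquad\E[W_x\mid u_s]=1,\qquad\E[W_x^{-r}\mid u_s]\le C_r.
\end{equation}
Thus all moments of $\log W_x$ are bounded. The two-sided form of \eqref{eq:p} gives $p_1(x-z)\le C(1+|x-y|)^{1+\alpha}p_1(y-z)$ for all $z$. It remains to take $s=t-1$.
\end{proof}

From now on $\alpha<2$ in \eqref{SHE}, except in Section \ref{sec:jump}. The functions $p_\tau$, $1\le\tau\le2$, are comparable. So \eqref{eq:onestep}, with $s=\lfloor t\rfloor-1$, also shows that for $t\ge2$, $\theta\in(0,1]$ and $r>0$,
\begin{equation}\label{eq:integer}
\|u_t(0)\|_\theta\asymp\|u_{\lfloor t\rfloor}(0)\|_\theta,
\qquad
\|1/u_t(0)\|_r\asymp\|1/u_{\lfloor t\rfloor}(0)\|_r.
\end{equation}
We may therefore work at integer times. The letter $R$ will denote an element of $\{1,2,4,\dots\}$. Put
\[
K_k(x,y):=\cZ_{k,k+1}(x,y),\qquad
K_k^R(x,y):=\cZ_{k,k+1}\Big(x,y;\sup_{k\le s\le k+1}|X_s-x|\le R\Big),
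\]
and set $K_k^{1/2}:=0$ and $K_k^\infty:=K_k$.

Only five properties of these kernels will matter. To cover lattice polymers as well, we state them on a space $\V$ which is either $\R$ (and then $d=1$) or $\Z^d$ with counting measure. We use the maximum norm, and write
\[
\mu:=d+\alpha,\qquad\theta_*:=d/\mu.
\]
Let $Z_{k,l}^R$ be the composition of the \emph{steps} $K_k^R,\dots,K_{l-1}^R$; it is the identity if $k=l$. Write $Z_n^R:=Z^R_{0,n}$, and omit the superscript $\infty$.

\begin{enumerate}
\item[(K1)] The families $(K_k^R)_R$, $k\ge0$, are independent and identically distributed, and their law is translation invariant. Also, $0\le K_k^R\uparrow K_k$ as $R\to\infty$, and $K_k^R(x,y)=0$ if $|x-y|>R$.
\item[(K2)] If the sets $A_i$ are more than $2R$ apart, then the restrictions of $K_0^R$ to the sets $A_i\times\V$ are independent.
\item[(K3)] $\E K_0(x,\star)=1$ and $\E K_0(x,y)\le C(1+|x-y|)^{-\mu}$. Moreover, if $|x-y|\le R/4$, then $\E(K_0-K_0^{R/2})(x,y)\le CR^{d-2\mu}$.
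\item[(K4)] $\|1/K_0(x,y)\|_r\le C_r(1+|x-y|)^\mu$ for every $r>0$.
\item[(K5)] $\E Z_n(\star,0)^\theta\le C\,\E Z_n(0,\star)^\theta$ for all $n$ and all $\theta\in(0,1]$.
\end{enumerate}

For \eqref{SHE}, (K1) and (K4) follow from Lemma \ref{lem:Z}, and (K5) from time reversal. Property (K2) holds because $K_0^R(x,\cdot)$ involves only the noise within distance $R$ of $x$. For the last bound in (K3) we may assume that $R\ge2$. Let $T$ be the exit time of $X$ from $[x-R/2,x+R/2]$. By the strong Markov property, \eqref{eq:p} and L\'evy's maximal inequality,
\[
\E(K_0-K_0^{R/2})(x,y)=\mathbf{E}_x\big[p_{1-T}(y-X_T);\,T<1\big]\le CR^{-1-\alpha}R^{-\alpha}.
\]

Here are some first consequences of (K1)--(K5). By (K3),
\begin{equation}\label{eq:long}
\E(K_0-K_0^{R/2})(x,y)\le CR^{-\mu}\qquad\text{for all $x,y$}.
\end{equation}
Define the \emph{cells} $I_i:=(i+[0,1)^d)\cap\V$, $i\in\Z^d$; each has measure one. By (K4),
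\begin{equation}\label{eq:C0}
C_0:=\sup_{x,y\in I_0}\E K_0(x,y)^{-1}\in[1,\infty).
\end{equation}
For $\theta\in(0,1]$ let $a_n(\theta):=\E Z_n(0,\star)^\theta$. By \eqref{eq:J} we have $a_{m+n}\ge a_ma_n$ and $C_0^{-n}\le a_n\le a_{n-1}\le1$. Thus we may define
\begin{equation}\label{eq:gamma}
\gamma(\theta):=\lim_{n\to\infty}\frac{\log a_n(\theta)}n=\sup_{n\ge1}\frac{\log a_n(\theta)}n,
\qquad\lambda:=\frac{\gamma(\theta_*)}{\theta_*}\in(-\infty,0].
\end{equation}
The ratio $\gamma(\theta)/\theta$ is nondecreasing. Finally, if we attach one more step at the beginning or at the end, then \eqref{eq:J}, \eqref{eq:C0} and (K5) give
\begin{equation}\label{eq:cell}
a_n(\theta)\le\E Z_n(I_0,\star)^\theta\le Ca_{n+1}(\theta),
\qquad\E Z_n(\star,I_0)^\theta\le Ca_{n+1}(\theta).
\end{equation}

\section{The longest jump}

The following reverse H\"older inequality is the core of Theorem \ref{th:main}. The number $\nu$ counts the pinned ends of the polymer.

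\begin{proposition}\label{pr:RH}
Assume \textup{(K1)--(K4)}. Let either $\nu=1$ and $Y=Z_n(0,\star)$, or $\nu=2$ and $Y=Z_n(0,0)$. Then, for all $n\ge3$ and $r\ge1$,
\[
\|Y\|_{\theta_*/\nu}\,\|1/Y\|_r\le C_r\,n^{A_\nu},
\qquad\text{where $A_1=4\mu$ and $A_2=11\mu$}.
\]
\end{proposition}

\begin{proof}
Put $\theta:=\theta_*/\nu<1$ and $Q_L:=\{x\in\V:|x|\le L\}$. For $0\le m\le n$ let
\[
M_m^R:=Z_m^R(Q_{2nR},\star).
\]
By \eqref{eq:J}, $\E(M_m^R)^\theta$ is nonincreasing in $m$.

\emph{Step 1. Rearrangement.} If $a,b,c\ge0$ are integers with sum $m\le n$, then
\begin{equation}\label{eq:merge}
\E Z_a^R(0,\star)^\theta\cdot\E Z_b^R(Q_{nR},\star)^\theta\cdot\E Z_c^R(\star,0)^\theta\le\E(M_m^R)^\theta.
\end{equation}
Indeed, no step moves farther than $R$, and so
\[
M_m^R\ge\int_{Q_{nR}}\d x\int\d y\ Z^R_{0,c}(\star,x)\,Z^R_{c,c+b}(x,y)\,Z^R_{c+b,m}(y,\star).
\]
Apply the lower bound in \eqref{eq:J}, with $\varrho$ given by the middle factor and with $\Psi$ the product of the two outer factors. By (K1), this is \eqref{eq:merge}.

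\emph{Step 2. Cutting at the longest jump.} We claim that
\begin{equation}\label{eq:cut}
\E Y^\theta\le Cn^{\kappa}\sum_R\E U_R^\theta,\qquad U_R:=R^{-\nu\mu}M^R_{n-\nu},
\end{equation}
where $\kappa=1$ if $\nu=1$, and $\kappa=2+\mu\theta$ if $\nu=2$.

The variable $Y$ is an integral of $\prod_{k<n}K_k(x_k,x_{k+1})$ with $x_0=0$. Define $Y^R$ by replacing every $K_k$ by $K_k^R$. Define $Y^{R,k}$ in the same way, except that the $k$th factor becomes $K_k^R-K_k^{R/2}$. Telescoping gives
\[
Y=\sum_R(Y^R-Y^{R/2})\le\sum_R\sum_{k<n}Y^{R,k}.
\]
Since $z\mapsto z^\theta$ is subadditive, it is enough to bound each $\E(Y^{R,k})^\theta$. All the points $x_i$ that contribute to $Y^{R,k}$ lie in $Q_{nR}$.

Let $\nu=1$. By \eqref{eq:long}, the conditional mean of $Y^{R,k}$, given all steps but the $k$th, is at most
\[
CR^{-\mu}\,Z^R_{0,k}(0,\star)\,Z^R_{k+1,n}(Q_{nR},\star).
\]
The two random factors are independent. Jensen's inequality and \eqref{eq:merge}, with $c=0$, give $\E(Y^{R,k})^\theta\le C\,\E U_R^\theta$.

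Let $\nu=2$, so that $x_n=0$. Consider first the part of $Y^{R,k}$ where $|x_{k+1}-x_k|\le R/4$. By (K3), its conditional mean given the other steps is at most
\[
CR^{-2\mu}\,Z^R_{0,k}(0,\star)\cdot R^d\cdot Z^R_{k+1,n}(\star,0).
\]
The measure of $Q_{nR}$ is at least $R^d$. Hence \eqref{eq:merge}, with $b=0$, bounds the $\theta$th moment of this part by $C\,\E(R^{-2\mu}M_{n-1}^R)^\theta\le C\,\E U_R^\theta$.

In the remaining part, the path has to return to $0$, so $|x_{l+1}-x_l|\ge R/(4n)$ for some $l\ne k$. Fix $l$, and write $\{k,l\}=\{i,j\}$ with $i<j$. By (K3) and \eqref{eq:long}, the conditional mean of this contribution, given all steps but these two, is at most
\[
Cn^\mu R^{-2\mu}\,Z^R_{0,i}(0,\star)\,Z^R_{i+1,j}(Q_{nR},\star)\,Z^R_{j+1,n}(\star,0).
\]
By \eqref{eq:merge}, its $\theta$th moment is at most $Cn^{\mu\theta}\E U_R^\theta$. We sum over $k$ and $l$ to obtain \eqref{eq:cut}.

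\emph{Step 3. Choice of a scale and a level.} If we restrict all the $x_k$ to $I_0$, then \eqref{eq:J} gives $\E Y^\theta\ge C_0^{-n}$. Also, $\E U_R\le Cn^dR^{-\alpha}$. Let $z$ range over the integer powers of $2$. Then
\[
\E U_R^\theta\le2\sum_zz^\theta\,\P\{U_R\ge z\},
\qquad
z^\theta\,\P\{U_R\ge z\}\le\min\big(z^\theta,\,Cn^dR^{-\alpha}z^{\theta-1}\big).
\]
Insert the first inequality in \eqref{eq:cut}. By the second, if $L$ is a large constant, the pairs $(R,z)$ with $\log R>Ln$ or $|\log z|>Ln$ contribute at most $\frac12C_0^{-n}$. At most $Cn^2$ pairs remain. So there is a nonrandom pair $(R,z)$ such that
\begin{equation}\label{eq:level}
z^\theta\pi\ge cn^{-\kappa-2}\,\E Y^\theta,\qquad\text{where }\pi:=\P\{U_R\ge z\}.
\end{equation}

\emph{Step 4. Lengthening the jump.} For $i\in\Z^d$ put
\[
M(i):=Z^R_{1,n-\nu+1}\big(10nRi+Q_{2nR},\,\star\big).
\]
This variable involves $K_k^R(x,\cdot)$ only for $x\in10nRi+Q_{3nR}$. By (K1) and (K2), the $M(i)$ are independent copies of $M^R_{n-\nu}$. Let $i_*$ be an index of least norm with $M(i_*)\ge R^{\nu\mu}z$, and let $D:=1+|i_*|$. Then $\P\{|i_*|>s\}\le\exp(-\pi s^d)$, and therefore
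\[
\|D^{\nu\mu}\|_r\le C_r\,\pi^{-\nu\mu/d}=C_r\,\pi^{-1/\theta}.
\]

Keep in $Y$ only the paths that enter $10nRi_*+Q_{2nR}$ at the first step and then contribute to $M(i_*)$. When $\nu=2$, their last step returns to $0$. These $\nu$ outer steps are independent of all the $M(i)$, and have length at most $10nRD$. By \eqref{eq:Jneg} and (K4),
\[
\E\big[Y^{-r}\,\big|\,\text{steps }1,\dots,n-\nu\big]\le C_r\,(nRD)^{\nu\mu r}\,(R^{\nu\mu}z)^{-r}.
\]
The powers of $R$ cancel. By \eqref{eq:level},
\[
\|1/Y\|_r\le C_r\,n^{\nu\mu}(z^\theta\pi)^{-1/\theta}\le C_r\,n^{\nu\mu+(\kappa+2)/\theta}\big/\|Y\|_\theta.
\]
The exponent is $\mu+3\mu/d$ for $\nu=1$, and $3\mu+8\mu/d$ for $\nu=2$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

We have to compare $a_n(\theta_*)$ with $\e^{\lambda\theta_*n}$, and to show that $\lambda<0$. For $\theta\in(0,1]$, $n\ge1$ and $\frac12\le R\le\infty$, define
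\[
S_n^R(\theta):=\sum_{i\in\Z^d}\E Z_n^R(I_0,I_i)^\theta,
\qquad
\sigma_R(\theta):=\sum_{|i|\le R+1}(1+|i|)^{-\mu\theta}.
\]
Note that $S_n^{1/2}=0$. We write $S_n:=S_n^\infty$.

\begin{lemma}\label{lem:S}
For all $k,n\ge1$,
\begin{equation}\label{eq:sub}
\E Z^R_{k(n+1)}(I_0,\star)^\theta\le\big[C\sigma_R(\theta)S_n^R(\theta)\big]^k,
\end{equation}
where $C$ depends only on the bound for $\E K_0$ in \textup{(K3)}. If $\theta_*<\theta\le1$ and $\frac12\le R<\infty$, then
\begin{equation}\label{eq:two}
c(\theta-\theta_*)\,\e^{n\gamma(\theta)}\le S_n(\theta)\le S_n^R(\theta)+\frac{Cn^{d+1}R^{d-\mu\theta}}{\theta-\theta_*}\,a_n(\theta),
\end{equation}
where $c$ and $C$ do not depend on $\theta$, $n$ or $R$.
\end{lemma}

\begin{proof}
Divide the $k(n+1)$ steps into $k$ groups, each made of a single step followed by a block of $n$ steps. Decompose the integral according to the cells in which each block begins and ends, and use the subadditivity of $z^\theta$. In each term, remove the $k$ single steps by the upper bound in \eqref{eq:J}. A single step from $I_i$ to $I_j$ leaves a factor of at most $C(1+|i-j|)^{-\mu\theta}\1_{\{|i-j|\le R+1\}}$. The blocks are independent, so summation over the cells gives \eqref{eq:sub}.

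Take $R=\infty$ in \eqref{eq:sub}, and let $k\to\infty$. Since $\sigma_\infty(\theta)\le C/(\theta-\theta_*)$ and $\gamma(\theta)\ge-\log C_0$, we obtain the first inequality in \eqref{eq:two}.

For the second, note that $(Z_n^R-Z_n^{R/2})(I_0,I_i)$ vanishes unless $|i|\le nR+1$. As in Step 2 above, its $\theta$th moment is at most
\[
CR^{-\mu\theta}\sum_{k<n}\E Z_k(I_0,\star)^\theta\;\E Z_{n-1-k}(\star,I_0)^\theta\le CnR^{-\mu\theta}a_n(\theta).
\]
We used \eqref{eq:cell} and $a_{k+1}a_{n-k}\le a_{n+1}\le a_n$. Now sum over $i$, and then over the dyadic scales that exceed the given one.
\end{proof}

For $n\ge2$ let $\vartheta_n:=\theta_*+(1-\theta_*)/n$. Since $a_n(1)=1$, H\"older's inequality gives
\[
a_n(\vartheta_n)\le a_n(\theta_*)^{1-1/n}\le C_0\,a_n(\theta_*).
\]
Also, $n\gamma(\vartheta_n)\ge\lambda\vartheta_nn\ge\lambda\theta_*n-|\lambda|$. Therefore \eqref{eq:two}, with $R=\frac12$, yields
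\begin{equation}\label{eq:critical}
cn^{-1}\e^{\lambda\theta_*n}\le S_n(\vartheta_n)\le Cn^{d+2}a_n(\theta_*).
\end{equation}
Thus $a_n(\theta_*)\ge cn^{-d-3}\e^{\lambda\theta_*n}$. Together with \eqref{eq:gamma} and Proposition \ref{pr:RH}, this proves that under (K1)--(K5),
\begin{equation}\label{eq:norms}
\|Z_n(0,\star)\|_{\theta_*}\le\e^{\lambda n},
\qquad
\|1/Z_n(0,\star)\|_r\le C_r\,n^{8\mu}\e^{-\lambda n}
\qquad(n\ge3).
\end{equation}

\begin{lemma}\label{lem:negative}
For \eqref{SHE} with $1<\alpha<2$, we have $\lambda<0$.
\end{lemma}

\begin{proof}
Consider flat data. Fix $t\ge0$ and $T>0$, and put $\ell:=T^{1/\alpha}$. The process $N_s:=(p_{2T-s}*u_{t+s})(0)$, $0\le s\le T$, is a positive, continuous, square-integrable martingale. Let $\bar u_i$ be the average of $u_{t+s}$ over $[i\ell,(i+1)\ell]$. By the two-sided form of \eqref{eq:p},
\[
\frac{\d\langle N\rangle_s}{\d s}=\int p_{2T-s}(y)^2u_{t+s}(y)^2\,\d y\ge\frac{c\,\bar u_0^2}{\ell},
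\qquad
N_s\le C\sum_i\frac{\bar u_i}{(1+|i|)^{1+\alpha}}.
\]
Because $(1+\alpha)/2>1$, stationarity and H\"older's inequality give
\[
\E N_s^{1/2}\le C\,\E\bar u_0^{1/2}\le C\big\{\E[\bar u_0^2N_s^{-3/2}]\big\}^{1/4}\big\{\E N_s^{1/2}\big\}^{3/4}.
\]
So $\E[\bar u_0^2N_s^{-3/2}]\ge c\,\E N_s^{1/2}$. By It\^o's formula, $\E N_T^{1/2}\le\e^{-cT/\ell}\,\E N_0^{1/2}$.

Now $p_{2T}\le Cp_T$, none of these constants depends on $t$ or $T$, and $T/\ell\to\infty$ as $T\to\infty$. For a large fixed $T$ we conclude that
\[
\E\big[(p_T*u_{t+T})(0)^{1/2}\big]\le\tfrac12\,\E\big[(p_T*u_t)(0)^{1/2}\big]\qquad(t\ge0).
\]
By \eqref{eq:J}, $\E u_t(0)^{1/2}\le\E[(p_T*u_t)(0)^{1/2}]$. Hence $\gamma(\frac12)<0$. Since $\theta_*<\frac12$, it follows that $\lambda\le2\gamma(\frac12)<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Consider flat data. By \eqref{eq:J}, the function $t\mapsto\E u_t(x)^{\theta_*}$ is supermultiplicative. By \eqref{eq:integer}, its exponential rate is $\lambda\theta_*$. Hence $\|u_t(x)\|_{\theta_*}\le\e^{\lambda t}$ for every real $t>0$. By \eqref{eq:norms} and \eqref{eq:integer},
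\[
\|1/u_t(x)\|_r\le C_r\,t^{8(1+\alpha)}\e^{-\lambda t}\qquad(t\ge3).
\]
Markov's inequality and Lemma \ref{lem:negative} now prove (i), and (i) implies (ii) for flat data.

For the narrow wedge, let $m:=\log\|u_t(0)\|_{\theta_*/2}$. Proposition \ref{pr:RH}, \eqref{eq:integer} and Markov's inequality give
\[
\P\{h_t(0)>m+a\}\le\e^{-\theta_*a/2},
\qquad
\P\{h_t(0)<m-11\mu\log t-a\}\le C\e^{-a}.
\]
This implies (ii).
\end{proof}

\section{High peaks}\label{sec:peaks}

In this section we assume that $\lambda<0$. Property (K4) enters here, as in Lemma \ref{lem:S}, only through \eqref{eq:C0}. Define
\[
\theta_c:=\sup\{\theta\in[\theta_*,1]:\gamma(\theta)=\lambda\theta\}.
\]
By \eqref{eq:gamma}, $\gamma$ is lower semicontinuous, and $\gamma(1)=0>\lambda$. Hence $\theta_c<1$ and $\gamma(\theta_c)=\lambda\theta_c$. Also, $\gamma(\theta)>\lambda\theta$ for $\theta>\theta_c$.

Introduce the normalized masses, and the first time at which one of them reaches a height $H\ge2$:
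\[
m_n(i):=\e^{-\lambda n}Z_n(I_0,I_i),\qquad
\mathcal M_n:=\sum_im_n(i),\qquad
\tau_H:=\inf\Big\{n\ge1:\max_im_n(i)\ge H\Big\}.
\]
By \eqref{eq:gamma} and \eqref{eq:cell},
\begin{equation}\label{eq:M}
\sup_n\E\mathcal M_n^{\theta_c}<\infty.
\end{equation}

We shall glue blocks together as follows. Let $f_0,\dots,f_k$ be nonnegative random kernels, where $f_l$ is carried by $I_{i_l}\times I_{i_{l+1}}$ and has total mass $b_l$. Compose them, with one step inserted between each consecutive pair. Suppose that these $k$ steps are independent of one another and of the $f_l$. By \eqref{eq:Jneg}, the total mass $B$ of the composition satisfies
\begin{equation}\label{eq:glue}
\E[B^{-1}\mid f_0,\dots,f_k]\le C_0^k/(b_0\cdots b_k).
\end{equation}

\begin{lemma}[High peaks are rare]\label{lem:rare}
$\P\{\tau_H<\infty\}\le(C_0/H)^{\theta_c}$.
\end{lemma}

\begin{proof}
Fix an integer $T$, and let $\pi:=\P\{\tau_H\le T\}$. Call the first trial a success if $\tau_H\le T$. In that case choose, by a fixed rule, a cell whose mass is at least $H$ at time $\tau_H$. Skip one step, and run the same trial afresh from that cell, with the later steps. Continue in this way. The first $k$ trials all succeed with probability $\pi^k$, and they then end at a time $n\le k(T+1)$.

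Split this event according to the times and cells at which the trials end. Each of the resulting disjoint events is independent of the steps that it skips. On each of them, \eqref{eq:glue} and $\lambda<0$ show that the conditional mean of $1/\mathcal M_n$, given the steps that are not skipped, is at most $(C_0/H)^k$. By Jensen's inequality and \eqref{eq:M},
\[
\pi^k(H/C_0)^{k\theta_c}\le\sum_{n\le k(T+1)}\E\mathcal M_n^{\theta_c}\le Ck(T+1).
\]
Take $k$th roots, let $k\to\infty$, and then let $T\to\infty$.
\end{proof}

On the other hand, a cell can produce a high peak at almost the cost that Lemma \ref{lem:rare} allows. So there cannot be many opportunities to do so.

\begin{lemma}\label{lem:opportunities}
Fix $\theta'\in(\theta_c,1)$, and let $V_n:=\sum_im_n(i)^{\theta'}\1_{\{m_n(i)\ge1/H\}}$. There is a constant $C=C(\theta')$ such that
\[
\E\sum_{1\le n<\tau_H}\min(V_n,H^{\theta'})\le CH^{\theta'-\theta_c}\log H\qquad(H\ge2).
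\]
\end{lemma}

\begin{proof}
Choose $\theta\in(\theta_c,\theta')$. By \eqref{eq:gamma} and \eqref{eq:two}, for every $N\ge2$ there is a scale $R\le N^C$ with $S_N^R(\theta)\ge c\,\e^{N\gamma(\theta)}$. That sum has at most $C(NR)^d$ nonzero terms, and $\gamma(\theta)>\lambda\theta$. Hence we can choose $N$, $R$ and $j\in\Z^d$ so that the $\theta$th moment of
\[
U:=C_0^{-1}\e^{-\lambda(N+1)}Z_N^R(I_0,I_j)
\]
is as large as we please. If $\P\{U\ge z\}<z^{-\theta'}$ for all $z\ge2$, then that moment is bounded in terms of $\theta$ and $\theta'$. We may therefore fix $N$, $R$, $j$ and $z\ge2$ such that
\begin{equation}\label{eq:block}
\P\{U\ge z\}\ge z^{-\theta'}.
\end{equation}

Condition on the steps before time $n$, and suppose that $\tau_H>n$. Divide the later steps into groups, each made of one skipped step followed by a block of $N$ steps. For each $i$ with $m_n(i)\ge1/H$, let $k_i$ be the least integer such that $m_n(i)z^{k_i}\ge2H$. Then $1\le k_i\le C\log H$.

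Let $E_i$ be the event that, for every $l=1,\dots,k_i$, the copy of $U$ that runs from $I_{i+(l-1)j}$ to $I_{i+lj}$ in the $l$th block is at least $z$. By \eqref{eq:block}, its conditional probability is at least
\[
z^{-k_i\theta'}\ge c\,\big(m_n(i)/H\big)^{\theta'}.
\]
By (K1) and (K2), these events are conditionally independent when $i$ ranges over one residue class modulo $10NR$. One such class carries a fixed proportion of $V_n$. So the conditional probability that some $E_i$ occurs is at least $c\min(V_nH^{-\theta'},1)$.

Now condition on the blocks too, and choose an $i$ for which $E_i$ occurs. By \eqref{eq:glue}, the conditional mean of $1/m_{n+k_i(N+1)}(i+k_ij)$ is at most $1/(2H)$. This mass is therefore at least $H$ with conditional probability at least $\frac12$. Consequently there is an integer $\ell\le C\log H$ such that
\[
\P\{n<\tau_H\le n+\ell\}\ge cH^{-\theta'}\,\E\big[\min(V_n,H^{\theta'});\,n<\tau_H\big]\qquad(n\ge1).
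\]
The left sides add up to at most $\ell\,\P\{\tau_H<\infty\}$, and Lemma \ref{lem:rare} finishes the proof.
\end{proof}

We deduce that a polynomial cutoff on the jumps is very costly.

\begin{proposition}\label{pr:cutoff}
Fix $A>0$ and $\varepsilon\in(0,1)$. If $\theta<\theta_c$ is close enough to $\theta_c$, then for all large $n$ and all $R\le n^A$,
\[
\E\big(\e^{-\lambda n}Z_n^R(I_0,\star)\big)^\theta\le\exp(-n^{1-\varepsilon}).
\]
\end{proposition}

\begin{proof}
Write $\theta=\theta_c-\eta$, with $0<\eta<\theta_c/2$. Put $B_0:=2(2d+1)/\theta_c$ and $B:=(2d+1)/\eta>B_0$. Let $R$ be large. Then
\begin{equation}\label{eq:sum}
\sum_{N=1}^R\e^{-\lambda\theta N}S_N^R(\theta)\le\E\sum_{N=1}^R\ \sum_{|i|\le R^2+1}m_N(i)^\theta.
\end{equation}
The double sum has at most $CR^{2d+1}$ terms. We divide it into three parts.

The terms with $m_N(i)<R^{-B_0}$ contribute at most $C$, because $B_0\theta\ge2d+1$.

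Next let $H_1:=R^B$. By H\"older's inequality, \eqref{eq:M} and Lemma \ref{lem:rare},
\[
\E\big[m_N(i)^\theta;\,\tau_{H_1}<\infty\big]\le CH_1^{-\eta}=CR^{-2d-1}.
\]
So the event $\{\tau_{H_1}<\infty\}$ also contributes at most $C$.

For the rest we use Lemma \ref{lem:opportunities} with $H:=H_1^2$. If $\tau_{H_1}=\infty$, then $\tau_H=\infty$, and for large $R$ we have $\sum_{|i|\le R^2+1}m_N(i)^{\theta'}\le CR^{2d}H_1^{\theta'}\le H^{\theta'}$. On this event, therefore,
\[
\sum_{|i|\le R^2+1}m_N(i)^\theta\,\1_{\{m_N(i)\ge R^{-B_0}\}}\le R^{B_0(\theta'-\theta)}\min(V_N,H^{\theta'}).
\]
The third part is thus at most $CR^{B_0(\theta'-\theta)+2B(\theta'-\theta_c)}\log R$. We choose $\theta'$ close to $\theta_c$, and find that \eqref{eq:sum} is at most $R^{(B_0+1)\eta}$ for large $R$.

Because $\theta\ge\theta_*-\eta$, we also have $\sigma_R(\theta)\le CR^{\mu\eta}$. Put $\delta:=\min(\varepsilon,1-\varepsilon)/(2A)$, and suppose that $\eta$ is so small that $(B_0+1+\mu)\eta<\min(\delta,1)$. For large $R$ there is then an integer $N\le\min(R^\delta,R)$ for which the bracket in \eqref{eq:sub} satisfies
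\[
C\sigma_R(\theta)S_N^R(\theta)\le\e^{\lambda\theta(N+1)-1}.
\]
Apply \eqref{eq:sub} with $k=\lfloor n/(N+1)\rfloor$, and remove the remaining steps by \eqref{eq:J}. This gives
\[
\E\big(\e^{-\lambda n}Z_n^R(I_0,\star)\big)^\theta\le\e^{-k+|\lambda|(N+1)}\le\exp\big(CR^\delta-\tfrac12nR^{-\delta}\big).
\]
The left side is nondecreasing in $R$, so it suffices to take $R\in[n^A,2n^A)$.
\end{proof}

\section{Proof of Theorem \ref{th:freeze}}\label{sec:freeze}

Section \ref{sec:peaks} applies, by Lemma \ref{lem:negative}.

\emph{Part (i).} By \eqref{eq:integer} we may consider integer times. For $\theta\le\theta_*$ the assertion follows from \eqref{eq:norms}, since $(\E Y^\theta)^{1/\theta}$ is nondecreasing in $\theta\ne0$. It remains to show that $\theta_c=\theta_*$.

Suppose that $\theta_c>\theta_*$. By \eqref{eq:gamma} and \eqref{eq:two}, there is an $A$ with the following property. For all large $n$ one can find $R\le n^A$ such that, for all $\theta\in[\frac12(\theta_*+\theta_c),\theta_c]$,
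\[
c\,\e^{\lambda\theta n}\le S_n^R(\theta)\le C(nR)^d\,\E Z_n^R(I_0,\star)^\theta.
\]
This contradicts Proposition \ref{pr:cutoff}.

\emph{Part (ii).} We may assume that $\varepsilon<1$. Let $G$ be the event in question, let $n:=\lfloor t\rfloor$, and choose $R\in[2t^A,4t^A)$. On $G$, the path stays within $R$ of its starting point during each step. By Lemma \ref{lem:Z}(i) and \eqref{eq:J},
\[
\E\cZ_{0,t}(0,\star;G)^\theta\le\E Z_n^R(0,\star)^\theta\le\E Z_n^R(I_0,\star)^\theta.
\]
Take $\theta$ from Proposition \ref{pr:cutoff}, applied with $A+1$ and $\varepsilon/2$. By the Cauchy--Schwarz inequality and \eqref{eq:norms},
\[
\E\,\mathbf{Q}_t(G)\le\E\,\mathbf{Q}_t(G)^{\theta/2}
\le\big\{\E\cZ_{0,t}(0,\star;G)^\theta\;\E u_t(0)^{-\theta}\big\}^{1/2}
\le Ct^C\exp\big(-\tfrac12n^{1-\varepsilon/2}\big).
\]

\emph{Part (iii).} Let $T$ be a large integer and $H:=T^A$. For $2\le n\le T$ put
\[
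\Xi_n:=\sum_im_n(i)\1_{\{m_n(i)<1/H\}}.
\]
Since $1-\vartheta_n\ge(1-\theta_*)/2$, \eqref{eq:critical} and \eqref{eq:gamma} give
\[
\E\,\Xi_n\le H^{-(1-\vartheta_n)}\,\e^{-\lambda\vartheta_nn}S_n(\vartheta_n)\le CT^{d+2}H^{-(1-\theta_*)/2}.
\]
Fix $A$ so large that $(\E\,\Xi_n)^{\theta_*}$ and $\P\{\tau_H<\infty\}$ are at most $1/T$ for large $T$. For $\theta'\in(\theta_*,1)$ we have $\mathcal M_n^{\theta'}\le V_n+\Xi_n^{\theta'}$. Given $\varepsilon>0$, choose $\theta'$ with $\max(A,1)(\theta'-\theta_*)<\varepsilon$. Since $\theta_c=\theta_*$, Lemma \ref{lem:opportunities} shows that for large $T$,
\[
\sum_{n=2}^T\E\min(\mathcal M_n,1)^{\theta'}\le CH^{\theta'-\theta_*}\log H+2\le T^\varepsilon.
\]
So all but $T^{1-\varepsilon}$ of these terms are at most $T^{2\varepsilon-1}$. By \eqref{eq:M}, $\E\log^+\mathcal M_n$ is bounded. For the corresponding $n$, two applications of Jensen's inequality give
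\[
\E\log Z_n(0,\star)-\lambda n\le\E\log\mathcal M_n\le C-\frac{1-2\varepsilon}{\theta'}\log T.
\]
The coefficient of $\log T$ tends to $-1/\theta_*=-(1+\alpha)$ as $\varepsilon\downarrow0$.\qed

\section{Proof of Corollary \ref{cor:jump}}\label{sec:jump}

We display the dependence on $\alpha$, and assume that $\alpha\in[\frac32,2]$. Let $u^{(\alpha)}$ solve \eqref{SHE} with one fixed noise and one fixed bounded initial function. We first show that
\begin{equation}\label{eq:conv}
D_\alpha(t):=\sup_x\E\big|u_t^{(\alpha)}(x)-u_t^{(2)}(x)\big|^2\to0\qquad\text{as $\alpha\uparrow2$, for each $t>0$}.
\end{equation}
On a bounded time interval, $\int p_s^{(\alpha)}(y)^2\,\d y\le Cs^{-2/3}$ uniformly in $\alpha$. The mild equation then shows that $D_\alpha$ is uniformly bounded there, and that
\[
D_\alpha(t)\le C\big\|p_t^{(\alpha)}-p_t^{(2)}\big\|_{L^1(\R)}^2
+C\int_0^t\big\|p_s^{(\alpha)}-p_s^{(2)}\big\|_{L^2(\R)}^2\,\d s
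+C\int_0^t\frac{D_\alpha(s)}{(t-s)^{2/3}}\,\d s.
\]
The first two terms tend to zero, by Scheff\'e's lemma and Plancherel's theorem. By Fatou's lemma, $\limsup_{\alpha\uparrow2}D_\alpha$ satisfies the homogeneous inequality, and so it vanishes. This proves \eqref{eq:conv}.

The formula for $\gamma$ in \eqref{eq:gamma} is a supremum, and it holds for $\alpha=2$ as well. Hence \eqref{eq:conv} implies that
\begin{equation}\label{eq:lsc}
\liminf_{\alpha\uparrow2}\gamma_\alpha(\theta)\ge\gamma_2(\theta)\qquad(0<\theta\le1).
\end{equation}

Now let $\frac13<\theta\le1$. For $\alpha$ near $2$, the product $(1+\alpha)\theta$ exceeds $1$ by a fixed amount. Recall that \eqref{eq:p} is uniform in $\alpha$. Thus \eqref{eq:sub} gives
\[
(N+1)\gamma_\alpha(\theta)\le\log\big[C_\theta\,S_N^{(\alpha)}(\theta)\big],
\]
where $C_\theta$ depends neither on $N$ nor on such $\alpha$. The terms of $S_N^{(\alpha)}(\theta)$ converge as $\alpha\uparrow2$, by \eqref{eq:conv} with the initial function $\1_{I_0}$. By Jensen's inequality they are at most $C_N(1+|i|)^{-(1+\alpha)\theta}$. So $S_N^{(\alpha)}(\theta)\to S_N^{(2)}(\theta)$.

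By Lemma \ref{lem:Z}, \eqref{eq:C0} and \eqref{eq:cell} hold for $\alpha=2$. Hence each term of $S_N^{(2)}(\theta)$ is at most $C\e^{N\gamma_2(\theta)}$. The terms with $|i|>N^2$ add up to at most $C\e^{-cN^3}$, by Jensen's inequality and the Gaussian tail bound. Therefore $S_N^{(2)}(\theta)\le CN^2\e^{N\gamma_2(\theta)}$. We let $\alpha\uparrow2$ and then $N\to\infty$. In view of \eqref{eq:lsc}, this proves that
\[
\lim_{\alpha\uparrow2}\gamma_\alpha(\theta)=\gamma_2(\theta)\qquad(\tfrac13<\theta\le1).
\]

Finally, $\frac13<1/(1+\alpha)$ when $\alpha<2$. By Theorem \ref{th:freeze}(i), $\gamma_\alpha(\theta)/\theta=\lambda(\alpha)$ for $0<\theta\le\frac13$, and $\lambda(\alpha)\le\gamma_\alpha(\theta)/\theta$ for $\theta>\frac13$. It follows that
\[
3\gamma_2(\tfrac13)\le\liminf_{\alpha\uparrow2}\lambda(\alpha)\le\limsup_{\alpha\uparrow2}\lambda(\alpha)\le\inf_{1/3<\theta\le1}\frac{\gamma_2(\theta)}\theta.
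\]
By \eqref{eq:GL}, both ends equal $(\frac19-1)/48=-1/54$.\qed

\section{Comments on lattice polymers}\label{sec:lattice}

Let $X$ now be a random walk on $\Z^d$, started at $0$, with step distribution $q$. Let the weights $w(k,x)$ be independent copies of a positive random variable $w$ that has mean one and finite negative moments of all orders. Define
\[
Z_n:=\mathbf{E}\prod_{k=1}^nw(k,X_k),\qquad\lambda:=\lim_{n\to\infty}\frac{\E\log Z_n}n,
\]
where $\mathbf{E}$ averages over the walk. The limit exists by superadditivity. Define $Z_n(0,0)$ by restricting the average to $\{X_n=0\}$, and let $\gamma(\theta)$ be the exponential rate of $\E Z_n^\theta$. The condition $\lambda<0$ is called very strong disorder; see \cite{Comets,CV,Wei} for criteria.

\begin{theorem}\label{th:lattice}
Let $d\ge1$.
\begin{enumerate}
\item[(i)] Suppose that $q(x)\asymp(1+|x|)^{-d-\alpha}$ for some $\alpha\in(0,\infty)$. Then, for $r\ge1$ and $n\ge3$,
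\[
\|\log Z_n-\lambda n\|_r+\|\log Z_n(0,0)-\E\log Z_n(0,0)\|_r\le C_r\log n.
\]
If $\lambda<0$, then all three parts of Theorem \ref{th:freeze} hold for $Z_n$, with $(d+\alpha)/d$ in place of $1+\alpha$.
\item[(ii)] Suppose instead that $q$ has finite support, and that $\lambda<0$. Then $\gamma(\theta)>\lambda\theta$ for every $\theta\in(0,1]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $K_k(x,y):=q(y-x)\,w(k+1,y)$ and $K_k^R(x,y):=K_k(x,y)\1_{\{|x-y|\le R\}}$. In case (i), properties (K1)--(K4) are immediate. Reverse time and reflect space to see that $Z_n(\star,0)$ has the law of $wZ_{n-1}$, with independent factors. Its $\theta$th moment is at most $a_{n-1}(\theta)\le C_0a_n(\theta)$, and this is (K5). By \eqref{eq:norms}, the two definitions of $\lambda$ agree. So (i) follows from \eqref{eq:norms}, Proposition \ref{pr:RH} and Section \ref{sec:freeze}.

For (ii) we may assume that $q(0)>0$, since a translation of $q$ does not change the law of $Z_n$. Then (K1)--(K3), (K5) and \eqref{eq:C0} hold for every $\alpha>0$. Nothing else was used to prove that $\theta_c=\theta_*$ when $\gamma(\theta_*)<0$. By Jensen's inequality, $\gamma(\theta)\ge\lambda\theta$. Suppose that equality holds for some $\theta\in(0,1]$, and choose $\alpha$ so large that $\theta_*<\theta$. Then $\gamma(\theta_*)=\lambda\theta_*<0$, and $\theta_c\ge\theta>\theta_*$. This is a contradiction.
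\end{proof}

Thus a power-law tail of the steps, however light, rules out KPZ fluctuations. By contrast, polymers with bounded steps in very strong disorder do not freeze at any positive order, in any dimension.

Several questions remain open. Theorem \ref{th:freeze}(iii) concerns the mean, and we have not decided whether $h_t(0)-\E h_t(0)$ is tight. We have not identified the coefficient of the logarithmic correction, or the true size of the longest jump. Finally, the rearrangement \eqref{eq:merge} depends on the linearity of the equation, so our proofs do not cover the general Lipschitz coefficients of \cite{FKM}.

\begin{small}
\begin{thebibliography}{99}

\bibitem{AZ} K.~S. Alexander and N. Zygouras, Subgaussian concentration and rates of convergence in directed polymers, \emph{Electron. J. Probab.} 18 (2013).

\bibitem{ACQ} G. Amir, I. Corwin and J. Quastel, Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions, \emph{Comm. Pure Appl. Math.} 64 (2011).

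\bibitem{BQS} M. Bal\'azs, J. Quastel and T. Sepp\"al\"ainen, Fluctuation exponent of the KPZ/stochastic Burgers equation, \emph{J. Amer. Math. Soc.} 24 (2011).

\bibitem{Bates} E. Bates, Localization of directed polymers with general reference walk, \emph{Electron. J. Probab.} 23 (2018).

\bibitem{BZ} I. Benjamini and O. Zeitouni, Tightness of fluctuations of first passage percolation on some large graphs, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2050, Springer, 2012.

\bibitem{BG} L. Bertini and G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, \emph{Comm. Math. Phys.} 183 (1997).

\bibitem{BlG} R.~M. Blumenthal and R.~K. Getoor, Some theorems on stable processes, \emph{Trans. Amer. Math. Soc.} 95 (1960).

\bibitem{BD} \'E. Brunet and B. Derrida, Shift in the velocity of a front due to a cutoff, \emph{Phys. Rev. E} 56 (1997).

\bibitem{CSZ} F. Caravenna, R. Sun and N. Zygouras, Polynomial chaos and scaling limits of disordered systems, \emph{J. Eur. Math. Soc.} 19 (2017).

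\bibitem{CD} L. Chen and R.~C. Dalang, Moments, intermittency and growth indices for the nonlinear fractional stochastic heat equation, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 3 (2015).

\bibitem{CK} L. Chen and K. Kim, On comparison principle and strict positivity of solutions to the nonlinear stochastic fractional heat equations, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017).

\bibitem{Comets} F. Comets, Weak disorder for low dimensional polymers: the model of stable laws, \emph{Markov Process. Related Fields} 13 (2007).

\bibitem{CV} F. Comets and V. Vargas, Majorizing multiplicative cascades for directed polymers in random media, \emph{ALEA} 2 (2006).

\bibitem{DT} S. Das and L.-C. Tsai, Fractional moments of the stochastic heat equation, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).

\bibitem{DH} F.~M. Dekking and B. Host, Limit distributions for minimal displacement of branching random walks, \emph{Probab. Theory Related Fields} 90 (1991).

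\bibitem{DS} B. Derrida and H. Spohn, Polymers on disordered trees, spin glasses, and traveling waves, \emph{J. Stat. Phys.} 51 (1988).

\bibitem{Ehrhard} A. Ehrhard, Sym\'etrisation dans l'espace de Gauss, \emph{Math. Scand.} 53 (1983).

\bibitem{FKM} M. Foondun, D. Khoshnevisan and P. Mahboubi, Analysis of the gradient of the solution to a stochastic heat equation via fractional Brownian motion, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 3 (2015).

\bibitem{GL} P. Ghosal and Y. Lin, Lyapunov exponents of the SHE under general initial data, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59 (2023).

\bibitem{Junk} S. Junk, Fluctuations of partition functions of directed polymers in weak disorder beyond the $L^2$-phase, \emph{Ann. Probab.} 53 (2025).

\bibitem{JL} S. Junk and H. Lacoin, Strong disorder and very strong disorder are equivalent for directed polymers, arXiv:2402.02562.

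\bibitem{PV} G. Paouris and P. Valettas, A Gaussian small deviation inequality for convex functions, \emph{Ann. Probab.} 46 (2018).

\bibitem{QTWX} B. Qian, M. Tong, R. Wang and Y. Xiao, Local linearization and exact oscillations for the nonlinear stochastic heat equation with spatially rough noise, arXiv:2610.19535.

\bibitem{QRV} J. Quastel, A. Ram\'irez and B. Vir\'ag, KPZ fluctuations in the planar stochastic heat equation, arXiv:2210.13607.

\bibitem{Wang} R. Wang, Analysis of the gradient for the stochastic fractional heat equation with spatially-colored noise in $\R^d$, arXiv:2210.11772.

\bibitem{Wei} R. Wei, On the long-range directed polymer model, \emph{J. Stat. Phys.} 165 (2016).

\end{thebibliography}
\end{small}

\end{document}
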